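# Dimension-Free Shadow Tomography in Polynomial Time with Fourth-Root Copy Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shadow tomography is the task of estimating the acceptance probabilities of $M$ measurements from few copies of an unknown quantum state. Sinha [16] showed that about $\sqrt M$ copies suffice in polynomial time, whatever the dimension. Smaller dimension-free bounds have so far come without an efficient algorithm. We give a polynomial-time algorithm that reaches accuracy $\varepsilon$ with $M^{1/4}\varepsilon^{-2}$ copies, up to logarithmic factors, for arbitrary measurements in any dimension. It builds a Hamiltonian from answers already obtained and averages each new observable along the flow of this Hamiltonian for a Gaussian time. By Stein's lemma, measuring the averaged observable barely affects the known answers. A leave-one-out argument then shows that it barely affects the unknown ones.

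## 1 Introduction

Let $\rho$ be an unknown state of $n$ qubits, and let $U_1,\dots,U_M$ be quantum circuits. Given independent copies of $\rho$, we wish to estimate all the numbers
$$\mu_j=\operatorname{tr}(\rho P_j),\qquad P_j=U_j^\dagger\big(|1\rangle\langle1|\otimes I\big)U_j, \tag{1}$$
to additive accuracy $\varepsilon$. Every two-outcome measurement given by a circuit has this form once its work qubits are included in $\rho$.

This problem, called shadow tomography, was introduced by Aaronson [1]. It arises whenever many properties must be read from a state that is costly to prepare, for instance in gradient estimation for quantum circuits [2]. Aaronson asked whether the number of copies can be independent of the dimension, and whether the procedure can be computationally efficient.

The two requirements have proved difficult to combine. The algorithms of [1, 3] use $\operatorname{poly}(n,\log M,1/\varepsilon)$ copies, but manipulate matrices of size $2^n$. The efficient methods of [13, 15] need special families of observables. Dimension-free polylogarithmic bounds have been obtained from pretty good measurements and a minimax argument [14], but we know of no polynomial-time implementation of them.

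For arbitrary measurements, the best dimension-free bound in polynomial time that we know of is Sinha's $O(\varepsilon^{-2}\sqrt M\log M)$ [16], whose logarithm is removed in [8]. The square root is a natural barrier. In large dimension it is necessary for any method that also answers adaptively chosen measurements, even for classical states [18]. To our knowledge, it has remained open whether an efficient dimension-free algorithm can do better when the list of measurements is given in advance.

We show that it can, in three steps. First, Section 2 constructs a measurement that nearly conserves a given Hamiltonian and depends on it only weakly. Second, Section 3 uses this measurement to answer about $R^4$ random questions from about $R$ copies. Third, Section 4 reduces the estimation of every $\mu_j$ to answering random questions. The result, Theorem 2, is a polynomial-time algorithm that uses
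$$M^{1/4}\,\varepsilon^{-2}\,\log^{O(1)}(M/\varepsilon)$$
copies.

The proofs are collected in the appendix.

## 2 Gaussian smoothing of a measurement

### 2.1 Notation

Hilbert spaces are finite dimensional. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_1$ for the trace norm or the $\ell_1$ norm. The Pauli matrices are $X,Y,Z$. A *reflection* is a Hermitian operator $A$ with $A^2=I$. On $R$ copies of a system, $B^{(c)}$ denotes $B$ acting on copy $c$, and $\bar B=R^{-1}\sum_cB^{(c)}$.

Running time counts calls to $U_j$ and $U_j^\dagger$, other one- and two-qubit gates, and classical operations, including draws of uniform and normal variables.

### 2.2 Stein's lemma and approximate conservation

Let $H$ be Hermitian, let $\tau>0$, and let $T\sim\mathcal N(0,\tau^2)$. We define
$$\mathcal S_H(A)=\mathbb E\big[e^{iTH}Ae^{-iTH}\big].$$
This map is a mixture of unitary conjugations. It fixes $H$, and it is self-adjoint for the trace pairing because $T$ is symmetric.

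Stein's lemma [17] gives $\mathbb E[f'(T)]=\tau^{-2}\mathbb E[Tf(T)]$ for any bounded function $f$ with a bounded continuous derivative. Applied to the entries of $f(t)=e^{itH}Ae^{-itH}$, it yields
$$i[H,\mathcal S_H(A)]=\tau^{-2}\,\mathbb E\big[T\,e^{iTH}Ae^{-iTH}\big]. \tag{2}$$
The commutator is thus an average of bounded operators, however badly $A$ fails to commute with $H$.

**Lemma 1.** *For Hermitian $H,H'$ and any operator $A$,*
$$\|[H,\mathcal S_H(A)]\|\le\|A\|/\tau,\qquad \|\mathcal S_H(A)-\mathcal S_{H'}(A)\|\le2\tau\|H-H'\|\,\|A\|.$$
*The second bound also holds with the trace norm on the left and on $A$.*

The two bounds pull $\tau$ in opposite directions. Balancing them produces the exponent $1/4$.

### 2.3 A weak measurement on $R$ copies

Let $B$ be Hermitian with $\|B\|\le1$. The *pointer measurement of $B$* acts on $R$ copies and a fresh qubit in the state $|+\rangle$. It applies
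$$\exp\big(-i\tfrac\pi4\,Z\otimes\bar B\big) \tag{3}$$
and then measures $Y$ on the qubit. If $B=\ell I$ with $\ell\in\{-1,1\}$, the outcome is $\ell$ with certainty.

Put $\theta=\pi/(4R)$. When the outcome is ignored, the reduced state of each copy evolves under the channel
$$\Lambda_B(\sigma)=\tfrac12\sum_{z=\pm1}e^{-iz\theta B}\sigma e^{iz\theta B}.$$
This holds whatever the joint state of the copies, as one sees by tracing out the qubit in the $Z$ basis.

**Lemma 2.** *Let $A,B,B'$ be Hermitian with norm at most one, and let $\sigma$ be a state.*

*(i) If $B=\mathcal S_H(A)$, then $\operatorname{tr}(\Lambda_B(\sigma)H)\le\operatorname{tr}(\sigma H)+\theta^2/\tau$.*

*(ii) $\|\Lambda_B(\sigma)-\Lambda_{B'}(\sigma)\|_1\le6\theta^2\|B-B'\|$.*

**Example 1.** On one qubit, take $H=E|1\rangle\langle1|$ with $E>0$, and $A=\cos\varphi\,Z+\sin\varphi\,X$. Then
$$\mathcal S_H(A)=\cos\varphi\,Z+e^{-\tau^2E^2/2}\sin\varphi\,X.$$
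The expectation in the ground state is unchanged, while the term that causes transitions is damped. The energy injected into the ground state by one measurement is at most $\theta^2Ee^{-\tau^2E^2}$. For $E=1/\tau$ and $\varphi=\pi/4$ it is of order $\theta^2/\tau$, so Lemma 2(i) has the right order.

**Remark 1.** Coupling a pointer weakly to many copies, so that each is disturbed at second order, is the idea behind [16]. Gaussian time filters are a standard tool in quantum Gibbs sampling [7]. They are used in [6] to measure thermal states of a known Hamiltonian. State repair [9] also keeps a state useful over many measurements, but it requires a way to check the answers. Here neither a Hamiltonian nor a check is given, so the Hamiltonian has to be learned from the state.

## 3 Answering random questions with few copies

### 3.1 Setting and procedure

We work under the following assumptions.

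- **A1.** A question $\omega$ is drawn from a distribution that we can sample. It comes with a known reflection $A_\omega$ and an unknown label $\ell(\omega)\in\{-1,1\}$.
- **A2.** We hold copies of a state $\sigma$ that answers a random question incorrectly with probability at most $\gamma$. That is, $\operatorname{tr}(\sigma h)\le\gamma$, where
$$h_\omega=\tfrac12\big(I-\ell(\omega)A_\omega\big),\qquad h=\mathbb E[h_\omega].$$

Fix integers $m,R\ge1$. Put $p_\star=\lceil\log_2m\rceil$ and $k_p=2^{\,2m-\lceil m/2^p\rceil}$. Then
$$k_0=2^m,\qquad 2^m\le k_p\le2^m\sqrt{k_{p-1}},\qquad k_{p_\star}=2^{2m-1}. \tag{4}$$
The procedure runs phases $p=0,\dots,p_\star$. Phase $p$ takes $R$ fresh copies of $\sigma$ and $k_p$ fresh independent questions, and has two steps.

1. If $p=0$, set $H=0$ and $\tau=1$. Otherwise, let $(\omega_i,a_i)_{i\le k}$ be the $k=k_{p-1}$ questions and answers of the previous phase, and set
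$$H=\frac1k\sum_{i=1}^k\frac{I-a_iA_{\omega_i}}2,\qquad\tau=\sqrt k. \tag{5}$$
2. For each new question $\omega$ in turn, perform the pointer measurement of $\mathcal S_H(A_\omega)$ on the $R$ copies. Record the outcome as the answer to $\omega$.

The output consists of the answers of the last phase.

### 3.2 Error of the procedure

Lemma 2(i) keeps the energy (5) low, so the copies continue to answer the old questions well. We must show that they also answer new questions well. We use a stability argument in the manner of [4], with one extra difficulty: the answers defining $H$ are dependent and may be wrong. The next lemma deals with this.

Let $e_{p,i}$ be the expected value of the observable $\mathcal S_H(h_\omega)$ on one copy just before step $i$ of phase $p$, where $\omega$ is the question of that step. The expectation is over all questions and outcomes. Put $e_p=\max_ie_{p,i}$.

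Let $\mathbb E^{(i)}$ refer to a modified run in which step $i$ of phase $p$ uses $\ell(\omega)I$ in place of $\mathcal S_H(A_\omega)$. That step then returns the true label and leaves the copies untouched. This run is used only in the analysis.

**Lemma 3.** *For every $[0,1]$-valued function $F$ of the questions and answers of phases $0,\dots,p$,*
$$\Big|\sqrt{\mathbb E F}-\sqrt{\mathbb E^{(i)}F}\Big|\le\sqrt{3e_p}.$$
*In particular, each answer of phase $p$ is wrong with probability at most $3e_p$.*

**Theorem 1.** *Under A1–A2, the procedure uses $(p_\star+1)R$ copies of $\sigma$ and answers $2^{2m-1}$ independent random questions. Each answer is wrong with probability at most*
$$540\,m^6\left(\gamma+\frac{2^m}{R^2}+2^{-m/2}\right).$$

Thus $N$ questions require $R$ of order $N^{1/4}$, up to logarithmic factors. The dimension plays no role.

### 3.3 Implementation

**Lemma 4.** *Suppose that $e^{i\varphi A_\omega}$ and $e^{i\varphi Z\otimes A_\omega}$ can be applied at cost $\Gamma$ for every question $\omega$ and real $\varphi$. Then the procedure can be carried out, with error at most $\alpha$ in total variation, at cost $\Gamma\operatorname{poly}(2^m,R,1/\alpha)$ and with the same number of copies.*

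## 4 Shadow tomography

Theorem 1 concerns most questions, whereas (1) requires every estimate to be accurate. We bridge the gap with exponential weights, as in boosting for queries [11]. The weights depend on the unknown $\mu_j$, and each random question will supply one draw from them. We assume $M\ge10$, repeating measurements if necessary.

### 4.1 Descent on an exponential potential

Fix $\lambda>0$ and a current estimate $y\in\mathbb R^M$. For a signed index $s=(j,b)\in\{1,\dots,M\}\times\{-1,1\}$, define
$$w_s=e^{\lambda b(\mu_j-y_j)},\qquad W(y)=\sum_sw_s,\qquad\pi_s=w_s/W(y).$$
Given an estimate $\hat\pi$ of $\pi$, we update $y$ by
$$y_j'=y_j+\frac{u_j}{2\lambda},\qquad u_j=\operatorname{sign}\big(\hat\pi_{(j,1)}-\hat\pi_{(j,-1)}\big), \tag{6}$$
with the convention $\operatorname{sign}(0)=1$.

**Lemma 5.** *Let $K\ge(2M)^2$ and $W(y)\le K$. If $W(y)\le K/2$, or if $\|\hat\pi-\pi\|_1\le0.2$, then $W(y')\le0.9K$.*

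### 4.2 Rejection sampling as a random question

Let $L=20M$. A question $\omega$ consists of $L$ independent pairs $(s_t,v_t)$, where $s_t$ is a uniform signed index and $v_t$ is an independent uniform variable on $[0,1]$. Its *value* is $s_t$ for the first $t$ such that $v_tK<w_{s_t}$, and $\bot$ if there is no such $t$.

We imitate this rule on $r$ copies of $\rho$. For $s_t=(j,b)$, let $\bar P_j$ be the average of $P_j$ over the $r$ copies, and let $Q_t$ be the spectral projector
$$Q_t=\mathbf 1\big\{v_tK<e^{\lambda b(\bar P_j-y_j)}\big\}.$$
Add a register with basis $|0\rangle,\dots,|L\rangle$, and let $X_t$ exchange $|0\rangle$ and $|t\rangle$. Define
$$V_\omega=V_L\cdots V_1,\qquad V_t=Q_t\otimes X_t+(I-Q_t)\otimes I,\qquad\sigma=\rho^{\otimes r}\otimes|0\rangle\langle0|.$$
After applying $V_\omega$ to $\sigma$, we read the register state $|t\rangle$ as $s_t$ and the state $|0\rangle$ as $\bot$.

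**Lemma 6.** *Suppose that $K/2\le W(y)\le K$ and $r\ge\lambda^2$.*

*(i) The value of $\omega$ is $\bot$ with probability at most $0.01$. Conditionally on not being $\bot$, it has law $\pi$.*

*(ii) The reading of the register differs from the value of $\omega$ with probability at most $40\lambda/\sqrt r$, on average over $\omega$.*

Encode the $2M+1$ possible values by strings of $\beta=\lceil\log_2(2M+1)\rceil$ signs. For a fixed position in the string, let $D_\omega$ be the diagonal operator on the register that gives the corresponding sign of the reading. Then $A_\omega=V_\omega^\dagger(I\otimes D_\omega)V_\omega$ is a reflection. Taking $\ell(\omega)$ to be the corresponding sign of the value, we obtain A1–A2 with $\gamma=40\lambda/\sqrt r$.

### 4.3 The algorithm

Start from $y=(1/2,\dots,1/2)$. Run one stage for each $\eta=1/4,1/8,\dots$, ending with the first $\eta\le\varepsilon$. A stage sets $\lambda=2\log(2M)/\eta$ and $K=(2M)^5$, and repeats the following round while $K>(2M)^2$.

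1. Draw $2^{2m-1}$ questions as in Section 4.2.
2. For each of the $\beta$ positions, run the procedure of Section 3, using these questions in its last phase.
3. Decode the answers, and let $\hat\pi_s$ be the fraction of questions decoded as $s$.
4. Apply (6), and replace $K$ by $0.9K$.

The parameters $m,R,r$ are specified in Appendix C.3.

**Theorem 2.** *There is an absolute constant $C$ with the following property. Let $M\ge10$ and $\varepsilon,\delta\in(0,1/2)$. For every state $\rho$ and all circuits $U_1,\dots,U_M$, the coordinatewise median $y$ of $O(\log(1/\delta))$ independent runs of the algorithm satisfies*
$$\max_j|y_j-\mu_j|\le\varepsilon$$
*with probability at least $1-\delta$. The total number of copies is at most*
$$C\,M^{1/4}\,\varepsilon^{-2}\,\log^C(M/\varepsilon)\,\log(1/\delta),$$
*and the running time is at most $(M/\varepsilon)^C\log(1/\delta)$. Neither bound depends on $n$.*

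**Remark 2.** The circuits are used only as black boxes. All other gates act on ancillas and on the first qubit of each copy.

## 5 Discussion

We have shown that the square root in the copy complexity of efficient, dimension-free shadow tomography can be replaced by a fourth root. The dependence on the accuracy remains $\varepsilon^{-2}$, up to logarithms. The method avoids the barrier for adaptive measurements because its questions are independent and identically distributed, so that past questions are representative of future ones.

The result does not determine the optimal exponent. We do not know whether polylogarithmically many copies suffice in polynomial time with no dependence on the dimension, and we prove no lower bound. In our analysis, $N$ measurements raise the energy by about $N/(R^2\tau)$, while one of the $k$ earlier answers has influence about $N\tau/(R^2k)$. Keeping both small forces $N\lesssim R^2\sqrt k$, whose fixed point is $R^4$. We have not optimized the logarithmic factors or the degree of the running time, and both are large.

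## Appendix A. Proofs of properties of the smoothed measurement

### A.1 Commutator and sensitivity bounds (Lemma 1)

The first bound follows from (2) and $\mathbb E|T|\le\tau$. For the second, Duhamel's formula gives $\|e^{iTH}-e^{iTH'}\|\le|T|\,\|H-H'\|$. Apply this to the factor on each side of $A$ and take expectations. The argument is the same in both norms. ∎

### A.2 Effect of one pointer measurement (Lemma 2)

For (i), put $f(x)=e^{ixB}He^{-ixB}$. Lemma 1 and $\|B\|\le1$ give
$$\|f''(x)\|=\|[B,[B,H]]\|\le2/\tau.$$
Taylor's formula then yields
$$\big\|\tfrac12\big(f(\theta)+f(-\theta)\big)-H\big\|\le\theta^2/\tau.$$
Taking the expectation in $\sigma$ proves (i).

For (ii), write $\operatorname{ad}_B=[B,\cdot\,]$, so that $\Lambda_B=\cos(\theta\operatorname{ad}_B)$. Put $\Delta=\|B-B'\|$. As maps on the trace class, $\operatorname{ad}_B$ and $\operatorname{ad}_{B'}$ have norm at most $2$, and their difference has norm at most $2\Delta$. Their $2j$-th powers therefore differ by at most $2j\,2^{2j}\Delta$. Summing the cosine series gives
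$$\|\Lambda_B(\sigma)-\Lambda_{B'}(\sigma)\|_1\le2\theta\sinh(2\theta)\,\Delta\le6\theta^2\Delta,$$
because $\sinh x\le3x/2$ on $[0,\pi/2]$. ∎

## Appendix B. Proofs for random questions

### B.1 Replacing one measurement by its label (Lemma 3)

Condition on the questions and answers of earlier phases, and on all questions of phase $p$. No operation in phase $p$ depends on an answer from the same phase. We may therefore purify the copies and postpone all pointer readouts to the end of the phase.

Let $\psi$ and $\psi'$ be the final vectors in the actual and modified runs. Let $\phi$ be their common vector before step $i$. Write $B=\mathcal S_H(A_\omega)$ and $\ell=\ell(\omega)$ for that step, and put
$$G=\tfrac12(I-\ell\bar B)=\frac1R\sum_c\mathcal S_H(h_\omega)^{(c)}.$$
Then $0\preceq G\preceq I$. Later steps apply the same unitaries in both runs. Using $|e^{ix}-1|\le|x|$ in (3), we obtain
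$$\|\psi-\psi'\|^2\le\frac{\pi^2}{16}\langle\phi,(\bar B-\ell I)^2\phi\rangle=\frac{\pi^2}4\langle\phi,G^2\phi\rangle\le3\langle\phi,G\phi\rangle.$$
The expectation of the right side is $3e_{p,i}$.

Under the conditioning, $F$ is an observable that is diagonal in the readout basis, with $0\preceq F\preceq I$. Hence
$$\big|\,\|F^{1/2}\psi\|-\|F^{1/2}\psi'\|\,\big|\le\|\psi-\psi'\|.$$
The triangle inequality in $L^2$, taken over the conditioning variables, proves the first claim. For the second, let $F$ indicate that answer $i$ is wrong, so that $\mathbb E^{(i)}F=0$. ∎

### B.2 Propagation of the error through the phases (Theorem 1)

Put $\xi=2^m/R^2+2^{-m/2}$, and note that $6\theta^2\le4/R^2$. For the value of $\tau$ used in a given phase and any Hermitian $H$, define
$$\Phi_H=\mathbb E_\omega\big[\Lambda_{\mathcal S_H(A_\omega)}\big],\qquad\sigma_t(H)=\mathcal S_H\big(\Phi_H^t(\sigma)\big).$$
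Given the Hamiltonian $H$ of the phase, the averaged state of one copy after $t$ steps is $\Phi_H^t(\sigma)$. The next question is independent of the past, and $\mathcal S_H$ is self-adjoint. Therefore
$$e_{p,t+1}=\mathbb E\operatorname{tr}\big(\sigma_t(H)\,h\big). \tag{7}$$

In phase $0$, Lemma 2(ii) with $B'=0$ gives $\|\sigma_t(0)-\sigma\|_1\le6t\theta^2\le4\xi$. Thus $e_0\le\gamma+4\xi$.

Now fix $p\ge1$ and $0\le t<k_p$, and use the notation of (5). By (4), we have $t\le2^m\tau$ and $\tau\ge2^{m/2}$.

*Step 1: the old questions.* Let $H^\star=k^{-1}\sum_ih_{\omega_i}$, and let $f$ be the fraction of wrong answers in phase $p-1$. Then $\|H-H^\star\|\le f$, and Lemma 3 gives $\mathbb Ef\le3e_{p-1}$.

Since $\mathcal S_H(H)=H$, Lemma 2(i) gives
$$\operatorname{tr}(\sigma_t(H)H)\le\operatorname{tr}(\sigma H)+t\theta^2/\tau\le\operatorname{tr}(\sigma H)+\xi.$$
Replace $H$ by $H^\star$ in both traces and use $\mathbb E\operatorname{tr}(\sigma H^\star)\le\gamma$. This yields
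$$\frac1k\sum_{i=1}^k\mathbb E\operatorname{tr}\big(\sigma_t(H)h_{\omega_i}\big)\le\gamma+\xi+6e_{p-1}. \tag{8}$$

*Step 2: deleting one term.* Let $H_i$ be $H$ with its $i$-th summand deleted, so that $\|H-H_i\|\le1/k$. By Lemmas 1 and 2(ii), the images of any state under $\Phi_H$ and $\Phi_{H_i}$ differ by at most $12\theta^2\tau/k$ in trace norm. Channels contract this norm. Telescoping over the $t$ steps, and applying Lemma 1 to the final smoothing, gives
$$\|\sigma_t(H)-\sigma_t(H_i)\|_1\le\frac{2\tau+12t\theta^2\tau}k=\frac2\tau+\frac{12t\theta^2}\tau\le8\xi. \tag{9}$$

*Step 3: the new questions.* Consider the run in which step $i$ of phase $p-1$ is modified. That step acts only on its own pointer. Hence $\omega_i$ is independent of the other questions and answers of the phase, and so of $H_i$. It follows that
$$\mathbb E^{(i)}\operatorname{tr}\big(\sigma_t(H_i)h\big)=\mathbb E^{(i)}\operatorname{tr}\big(\sigma_t(H_i)h_{\omega_i}\big).$$
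Both traces lie in $[0,1]$. Applying Lemma 3 to each side gives
$$\sqrt{\mathbb E\operatorname{tr}(\sigma_t(H_i)h)}\le\sqrt{\mathbb E\operatorname{tr}(\sigma_t(H_i)h_{\omega_i})}+2\sqrt{3e_{p-1}},$$
and therefore
$$\mathbb E\operatorname{tr}\big(\sigma_t(H_i)h\big)\le2\,\mathbb E\operatorname{tr}\big(\sigma_t(H_i)h_{\omega_i}\big)+24e_{p-1}.$$
Use (9) on both sides, average over $i$, and apply (7) and (8). We obtain
$$e_p\le8\xi+2\big(8\xi+\gamma+\xi+6e_{p-1}\big)+24e_{p-1}=36e_{p-1}+2\gamma+26\xi.$$

*Conclusion.* The last inequality implies $e_p+\gamma+\xi\le36(e_{p-1}+\gamma+\xi)$. Since $e_0+\gamma+\xi\le5(\gamma+\xi)$ and $36^{p_\star}\le36m^6$, we have $e_{p_\star}\le180m^6(\gamma+\xi)$. Lemma 3 completes the proof. ∎

### B.3 Simulation of the pointer measurements (Lemma 4)

The unitary (3) is the product over copies of $\exp(-i\theta Z\otimes B^{(c)})$. The whole procedure contains at most $N_0=R(p_\star+1)2^{2m}$ such factors. We approximate each by a randomized product formula, as in [5].

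Repeat the following $q$ times. Draw a fresh $T\sim\mathcal N(0,\tau^2)$ and apply
$$e^{iTH}\exp\big(-i(\theta/q)Z\otimes A_\omega\big)e^{-iTH}.$$
The averaged channel agrees with conjugation by $\exp(-i(\theta/q)Z\otimes B)$ to first order in $\theta/q$. Each of the two Taylor remainders has diamond norm at most $2(\theta/q)^2$. The error over $q$ repetitions is thus at most $4/q$.

It remains to implement $e^{\pm iTH}$. For Hermitian $G_1,\dots,G_k$, the first-order Trotter bound [10] states that
$$\Big\|e^{iT\sum_iG_i}-\Big(\prod_ie^{iTG_i/q'}\Big)^{q'}\Big\|\le\frac{T^2}{2q'}\sum_{i<j}\|[G_i,G_j]\|.$$
For the $k$ summands of $H$, each of norm at most $1/k$, the right side is at most $T^2/(2q')$. Each Trotter factor is of the form $e^{i\varphi A_{\omega_i}}$, up to a phase. After averaging over $T$, these approximations add at most $2q\tau^2/q'$ to the diamond error of one factor of (3).

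Take $q=\lceil8N_0/\alpha\rceil$ and $q'=\lceil4N_0q\tau^2/\alpha\rceil$. The bounds hold for every classical history, so the total error is at most $\alpha$. All the counts are polynomial in $2^m$, $R$ and $1/\alpha$. ∎

## Appendix C. Proofs for shadow tomography

### C.1 Decrease of the potential (Lemma 5)

The update multiplies each weight by at most $e^{1/2}$. If $W(y)\le K/2$, then $W(y')\le e^{1/2}K/2<0.9K$.

Otherwise $W(y)\ge2M^2$. Put $g_j=\pi_{(j,1)}-\pi_{(j,-1)}$, and define $\hat g$ from $\hat\pi$ in the same way. For each $j$, one of $w_{(j,1)}$ and $w_{(j,-1)}$ is at most $1$. Hence $\|g\|_1\ge1-2M/W(y)\ge0.9$, and
$$\langle u,g\rangle\ge\|g\|_1-2\|g-\hat g\|_1\ge0.5.$$
It follows that
$$W(y')/W(y)=\cosh\tfrac12-\langle u,g\rangle\sinh\tfrac12\le\cosh\tfrac12-\tfrac12\sinh\tfrac12<0.9.\qquad∎$$

### C.2 Accuracy of the rejection sampler (Lemma 6)

Since $w_s\le K$, a trial proposes and accepts $s$ with probability $w_s/(2MK)$. Its total acceptance probability lies between $1/(4M)$ and $1/(2M)$. The first accepted index therefore has law $\pi$, and all $L$ trials fail with probability at most $e^{-5}<0.01$. This proves (i).

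For (ii), a direct computation gives
$$V_\omega(\psi\otimes|0\rangle)=\sum_{t=1}^LQ_t(I-Q_{t-1})\cdots(I-Q_1)\psi\otimes|t\rangle+(I-Q_L)\cdots(I-Q_1)\psi\otimes|0\rangle.$$
The register thus records the first acceptance in a sequence of projective tests. Gao's union bound [12] states that, for any state $\varrho$ and projectors $\Pi_1,\dots,\Pi_t$,
$$1-\operatorname{tr}(\Pi_t\cdots\Pi_1\varrho\,\Pi_1\cdots\Pi_t)\le4\sum_{i\le t}\operatorname{tr}\big(\varrho(I-\Pi_i)\big).$$
We apply it to the projectors that agree with the classical trials, up to the first classical acceptance. The error probability is then at most $4\sum_{t\le L}d_t$. Here $d_t$ is the probability that test $t$, performed on a fresh $\rho^{\otimes r}$, disagrees with trial $t$.

For $s_t=s=(j,b)$, the measured value of $\bar P_j$ is $\mu_j+\zeta$, where $\zeta$ is the centred mean of $r$ Bernoulli variables. A disagreement requires $v_tK$ to lie between $w_s$ and $w_se^{\lambda b\zeta}$. By Hoeffding's lemma, Jensen's inequality and $r\ge\lambda^2$,
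$$\mathbb E\big(e^{\lambda b\zeta}-1\big)^2\le e^{\lambda^2/(2r)}-1\le\lambda^2/r.$$
Averaging over $s_t$ and $v_t$ gives
$$\mathbb Ed_t\le\frac{W(y)}{2MK}\,\frac\lambda{\sqrt r}\le\frac\lambda{2M\sqrt r}.$$
Multiplying by $4L=80M$ proves (ii). ∎

### C.3 Correctness and cost (Theorem 2)

*Parameters.* Write $\mathcal L=\log(M/\varepsilon)$. There are $O(\log(1/\varepsilon))$ stages of $O(\log M)$ rounds each, so the total number of rounds is $J=O(\mathcal L^2)$. Put $\kappa=1/(400\beta J)$. Let $m$ be the least positive integer such that
$$2^{2m-1}\ge2M(200J)^2\qquad\text{and}\qquad1620\,m^6\,2^{-m/2}\le\kappa.$$
Set
$$R=\Big\lceil\big(1620\,m^6\,2^m/\kappa\big)^{1/2}\Big\rceil,\qquad r=\Big\lceil\big(40\lambda\cdot1620\,m^6/\kappa\big)^2\Big\rceil.$$
Since $\lambda\le4\log(2M)/\varepsilon$ in every stage, these choices satisfy
$$m=O(\mathcal L),\qquad2^m\le\sqrt M\,\mathcal L^{O(1)},\qquad R\le M^{1/4}\mathcal L^{O(1)},\qquad r\le\varepsilon^{-2}\mathcal L^{O(1)}.$$

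*One round.* Condition on the earlier rounds, and suppose that $W(y)\le K$. If $W(y)\le K/2$, Lemma 5 applies whatever the answers are.

Otherwise, Lemma 6 and Theorem 1 show that each decoded sign is wrong with probability at most $\kappa$. Let $N=2^{2m-1}$. The difference between $\hat\pi$ and $\pi$ has three sources.

- The value $\bot$ contributes at most $0.01$ in $\ell_1$ norm.
- The sampling error of the true values contributes at most $\sqrt{2M/N}\le1/(200J)$ in expectation.
- Wrong decodings contribute at most $2\beta\kappa=1/(200J)$ in expectation.

By Markov's inequality, $\|\hat\pi-\pi\|_1>0.2$ has probability at most $1/(19J)$. Outside this event, Lemma 5 gives $W(y')\le0.9K$.

*One stage.* Suppose that the stage starts with $\|y-\mu\|_\infty\le2\eta$, as the first stage does. Then
$$W(y)\le2Me^{2\lambda\eta}=(2M)^5.$$
If no round fails, the inequality $W(y)\le K$ is maintained. The stage then ends with $W(y)\le(2M)^2=e^{\lambda\eta}$, which implies $\|y-\mu\|_\infty\le\eta$. A union bound over the $J$ rounds shows that the ideal algorithm reaches accuracy $\varepsilon$ with probability at least $18/19$.

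*Cost.* One run uses at most
$$J\beta(p_\star+1)Rr\le M^{1/4}\varepsilon^{-2}\mathcal L^{O(1)}$$
copies of $\rho$.

To apply $V_t$, we apply $U_j$ to the $r$ copies and count the first qubits equal to $1$. We apply $X_t$ conditionally on this count, and then undo the counting and the calls. Hence $V_\omega$ and $V_\omega^\dagger$ cost $\operatorname{poly}(M,r)$. Conjugating a diagonal phase operator by $V_\omega$ implements $e^{i\varphi A_\omega}$ or $e^{i\varphi Z\otimes A_\omega}$ at a cost of the same order.

Lemma 4 with $\alpha=1/(10J\beta)$ now gives running time $\operatorname{poly}(M,1/\varepsilon)$, and adds at most $1/10$ to the failure probability. Each run therefore succeeds with probability greater than $4/5$. By Hoeffding's inequality, more than half of $O(\log(1/\delta))$ independent runs succeed with probability at least $1-\delta$. On this event, their coordinatewise median is within $\varepsilon$ of every $\mu_j$. ∎

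## References

The preprints [6, 8, 14] are cited from memory and for context only. No proof depends on them.

1. S. Aaronson. Shadow tomography of quantum states. *STOC*, 2018.
2. A. Abbas, R. King, H.-Y. Huang, W. J. Huggins, R. Movassagh, D. Gilboa and J. R. McClean. On quantum backpropagation, information reuse, and cheating measurement collapse. *NeurIPS*, 2023.
3. C. Bădescu and R. O'Donnell. Improved quantum data analysis. *STOC*, 2021.
4. O. Bousquet and A. Elisseeff. Stability and generalization. *Journal of Machine Learning Research*, 2, 2002.
5. E. Campbell. Random compiler for fast Hamiltonian simulation. *Physical Review Letters*, 123, 2019.
6. C.-F. Chen and A. Gilyén. Efficient shadow tomography of thermal states. Preprint, 2026.
7. C.-F. Chen, M. J. Kastoryano, F. G. S. L. Brandão and A. Gilyén. Quantum thermal state preparation. Preprint, 2023.
8. S. Chen, R. O'Donnell, A. Pelecanos and J. Wright. Online shadow tomography matching the classical bounds. Preprint, 2026.
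9. A. Chiesa, F. Ma, N. Spooner and M. Zhandry. Post-quantum succinct arguments: breaking the quantum rewinding barrier. *FOCS*, 2021.
10. A. M. Childs, Y. Su, M. C. Tran, N. Wiebe and S. Zhu. Theory of Trotter error with commutator scaling. *Physical Review X*, 11, 2021.
11. C. Dwork, G. N. Rothblum and S. Vadhan. Boosting and differential privacy. *FOCS*, 2010.
12. J. Gao. Quantum union bounds for sequential projective measurements. *Physical Review A*, 92, 2015.
13. H.-Y. Huang, R. Kueng and J. Preskill. Predicting many properties of a quantum system from very few measurements. *Nature Physics*, 16, 2020.
14. F. G. Jeronimo, Q. Huang and L. Liu. Dimension-free polylogarithmic quantum shadow tomography. Preprint, 2026.
15. R. King, D. Gosset, R. Kothari and R. Babbush. Triply efficient shadow tomography. *PRX Quantum*, 6, 2025.
16. P. Sinha. Dimension independent and computationally efficient shadow tomography. *STOC*, 2025.
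17. C. M. Stein. Estimation of the mean of a multivariate normal distribution. *Annals of Statistics*, 9, 1981.
18. T. Steinke and J. Ullman. Interactive fingerprinting codes and the hardness of preventing false discovery. *COLT*, 2015.
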